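\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\FC}{\mathfrak{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\alc}{\mathfrak{a}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ch}{ch}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Tilt}{\mathrm{Tilt}}
\newcommand{\Alg}{\mathrm{Alg}}
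\newcommand{\PrR}{\mathbf{Pr}_R}
\newcommand{\DMFC}{\mathbf{DMFC}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\one}{\mathbf1}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Extended TQFT]{Extended TQFT arising from derived multi-fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a symmetric monoidal $(\infty,3)$-category with duals whose objects, the derived multi-fusion categories, are certain 2-periodic monoidal dg categories. We prove that the modular category $\CC(\g,k)$ is the Drinfeld center of one of them, for every simple Lie algebra $\g$ and every level $k$. The same holds for all nondegenerate braided fusion categories in the subgroup of the Witt group generated by these and the pointed ones, which conjecturally includes every unitary modular category. For such categories the enrichment in Zheng's construction can be removed, and the value on a point is an ordinary monoidal dg category, built from quantum Borel algebras.
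\end{abstract}

\maketitle

\section{Introduction}

Witten's Chern-Simons theory \cite{Wi} is described mathematically by the Reshetikhin-Turaev invariants \cite{RT}, whose input is a modular tensor category $\CC$. The basic examples are the categories $\CC(\g,k)$ attached to a simple Lie algebra and a level, and the pointed categories attached to tori. The invariants belong to a TQFT in dimensions 1, 2 and 3 which assigns $\CC$ to the circle. By the cobordism hypothesis \cite{BD,Lu1}, an extension to dimension zero requires a fully dualizable object whose center is $\CC$. The model case is Turaev-Viro theory, where this object is a fusion category \cite{DSS}. However, $\CC$ is the Drinfeld center of a fusion category only if its class in the Witt group $\CW$ vanishes \cite{DMNO}, and the classes of the $\CC(\mathfrak{sl}_2,k)$ already generate a subgroup of infinite rank \cite{DNO}.

\smallskip

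Several ways around this obstruction are known. The proposals of \cite{FHLT} for tori and of Henriques \cite{He} for loop groups use categories of an analytic nature. Zheng \cite{Zh} proved that enriched unitary multi-fusion categories form a symmetric monoidal $(4,3)$-category with duals, in which every unitary modular category $\CC$ is the center of an object $(\CC,\bar\CC)$. The enrichment has a price. As in Walker's description of Reshetikhin-Turaev theory relative to Crane-Yetter theory (see \cite{Hai,FST}), a closed 3-manifold receives a vector in a line instead of a number. Freed, Scheimbauer and Teleman \cite{FST} pointed out that a fully local trivialization of Crane-Yetter theory is missing, and they supplied one for every Witt class. They adjoin to the 3-category of fusion categories new direct summands, indexed by an extension of $\CW$. The new objects are introduced formally and receive no nonzero morphism from the unit.

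This leaves open whether a category with nontrivial Witt class can be the Drinfeld center of an actual monoidal linear category which is fully dualizable in a Morita 3-category. In this direction, Brochier, Jordan, Safronov and Snyder \cite[Section 4]{BJSS} ask whether $\CW$ embeds in the Picard group of presentable braided categories, and Scheimbauer and Van Dyke \cite{SV} ask which Witt classes vanish when analytic coefficients are allowed.

\smallskip

In this paper we show that, for Chern-Simons theory, the obstruction disappears on passing to dg categories over $R=\C[u^{\pm1}]$, $\deg u=2$. We introduce derived multi-fusion categories and prove that they form a symmetric monoidal $(\infty,3)$-category with duals (Theorem \ref{thm:dual}). Let $\CW_{CS}\subset\CW$ be the subgroup generated by the categories $\CC(\g,k)$, the pointed categories, and their Galois conjugates. Our main result (Theorem \ref{thm:main}) is that \emph{every nondegenerate braided fusion category $\CC$ with class in $\CW_{CS}$ becomes, over $R$, the Drinfeld center of a derived multi-fusion category $\CA$, and $\CA$ trivializes $\CC$ in the Morita 4-category}. Consequently every object of Zheng's $(4,3)$-category with such a Witt class can be replaced by an unenriched one (Corollary \ref{cor:enriched}). The resulting TQFT has numerical invariants and, unlike the new theories of \cite{FST}, a nonzero topological boundary theory.

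We do not reach all of $\CW$. Whether $\CW_{CS}$ contains every unitary class is an open question of \cite[Section 6]{DMNO}, and a positive answer is conjectured in \cite{BCPT}. If the answer is positive, our result applies to all the objects of \cite{Zh}.

\smallskip

The basic example of $\CA$ is the derived category of the quantum Borel algebra, base changed along the semisimplification of tilting modules. Its center turns out to be the product of $\CC(\g,k)$ and a pointed category (Theorem \ref{thm:borel}), and the pointed factor is then cancelled by the same construction for $\mathfrak{sp}_{2n}$ at level zero. The central structure on Borel modules and its relation to Kempf vanishing are known \cite{APW,NP}. Lemmas \ref{lem:hc} and \ref{lem:wall} adapt the Harish-Chandra homomorphism and the translation principle \cite[II.7]{Ja}. The shape of Theorem \ref{thm:borel} was suggested by the realization of small quantum groups as relative centers \cite{LW} and by the Kazama-Suzuki cosets \cite{KS}, although neither enters the proofs. Lower dualizability of rigid dg categories goes back to \cite{BN}.

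\section{Rigid dg categories}\label{sec:rigid}

This section fixes notation and collects the facts that we take from the literature.

\smallskip

We regard $R=\C[u^{\pm1}]$ as a commutative dg algebra with zero differential. Every $R$-module is a direct sum of copies of $R$ and $R[1]$. It is perfect if the number of summands, its \emph{rank}, is finite. A \emph{dg category} is an $R$-linear presentable stable $\infty$-category, and functors between dg categories are $R$-linear and preserve colimits. They form a closed symmetric monoidal $(\infty,2)$-category $\PrR$ with tensor product $\boxtimes$, unit $\Mod_R$ and internal hom $\Fun$. We write $\Hom$ for $R$-modules of morphisms, $V^\vee=\Hom(V,R)$ and $\CM^\vee=\Fun(\CM,\Mod_R)$. Equalities of morphisms hold in the homotopy category, and generation means generation under colimits and shifts. Coends are derived and are taken over compact objects.

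A compactly generated dg category $\CM$ is \emph{proper} if $\Hom(x,y)$ is perfect for all compact $x,y$. It is \emph{smooth} if $\Id_\CM$ is compact in $\Fun(\CM,\CM)$, and \emph{saturated} if it is smooth and proper. The following facts are standard (see \cite{TV}). Saturated categories are closed under $\boxtimes$ and duals. An object $y$ of a saturated category is compact if and only if $\Hom(x,y)$ is perfect for all compact $x$. A functor between saturated categories is compact if and only if it preserves compact objects, and then it has left and right adjoints with the same property.

A \emph{Serre functor} of a proper category is an autoequivalence $S$ with $\Hom(x,y)^\vee\simeq\Hom(y,Sx)$ naturally in compact $x,y$.

\smallskip

A monoidal dg category $\CA$ is \emph{rigid} if it is compactly generated, its unit is compact, and its compact objects have left and right duals. We write $c^*$ for the dual with evaluation $c^*\otimes c\to\one$. A rigid $\CA$ has the following properties \cite[Chapter 1, Sections 8 and 9]{GR}.
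\begin{itemize}
\item[(R1)] A colimit preserving left or right adjoint of an $\CA$-module functor is an $\CA$-module functor.
\item[(R2)] For compactly generated right and left modules $\CM,\CN$, the functor $s:\CM\boxtimes\CN\to\CM\boxtimes_\CA\CN$ preserves compact objects, and its image generates.
\item[(R3)] A compactly generated left module $\CM$ is dualizable, that is, $\Fun_\CA(\CM,\CA)\boxtimes_\CA\CN\simeq\Fun_\CA(\CM,\CN)$ for all left modules $\CN$. Composition with $\Hom(\one,-)$ is an equivalence $\Fun_\CA(\CM,\CA)\simeq\CM^\vee$.
\end{itemize}
For compact $x\in\CM$, let $[x,-]:\CM\to\CA$ be the right adjoint of $-\odot x$. It corresponds to $\Hom(x,-)$ under (R3), and by adjunction
\begin{equation}\label{eq:free}
 \Hom([x,-]\odot y,\,G)\simeq\Hom(y,G(x)),\qquad G\in\Fun_\CA(\CM,\CN),\ y\in\CN.
\end{equation}

Put $\CA^e=\CA\boxtimes\CA^\rev$. The \emph{Drinfeld center} $Z(\CA)=\Fun_{\CA^e}(\CA,\CA)$ is a \emph{braided} dg category, by which we mean an $E_2$-algebra in $\PrR$. By (R3), $Z(\CA\boxtimes\CA')\simeq Z(\CA)\boxtimes Z(\CA')$ for rigid $\CA,\CA'$. The functor $U:Z(\CA)\to\CA$, $z\mapsto z(\one)$, is monoidal and conservative. Each $z$ has a half-braiding $\sigma_z(c):c\otimes Uz\to Uz\otimes c$, and the braiding $z\otimes z'\to z'\otimes z$ lifts $\sigma_{z'}(Uz)$. By \eqref{eq:free}, $U$ has the left adjoint $I(x)=[\one,-]\odot x$. Since $[\one,\one]=\int^c c^*\boxtimes c$ in $\CA^e$, we have
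\begin{equation}\label{eq:monad}
 UI(x)=\int^c c^*\otimes x\otimes c .
\end{equation}
If $\hat f:I(x)\to z$ is adjoint to $f:x\to Uz$, then $U\hat f$ is induced by the maps
\begin{equation}\label{eq:adjoint}
 c^*\otimes x\otimes c\xrightarrow{\ f\ }c^*\otimes Uz\otimes c\xrightarrow{\sigma_z(c)^{-1}}c^*\otimes c\otimes Uz\xrightarrow{\ \mathrm{ev}\ }Uz .
\end{equation}

\smallskip

Monoidal dg categories form a symmetric monoidal Morita $(\infty,3)$-category $\Alg_1(\PrR)$, and braided ones form an $(\infty,4)$-category $\Alg_2(\PrR)$ \cite{Hau,JFS}. A morphism $\CB\to\Mod_R$ in the latter is a monoidal dg category $\CA$ with a braided functor $\CB\to Z(\CA)$. We call $\CA$ \emph{invertible over $\CB$} if this morphism is invertible. Composition of morphisms is relative tensor product. By (R2), a relative tensor product of rigid categories over a rigid braided category is rigid.

\begin{thm}[\cite{BJSS}, Section 2]\label{thm:bjss}
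A morphism $\CA:\CB\to\Mod_R$ has the right adjoint $\CA^\rev$. The unit and counit are given by $\CA$, regarded as a $\CB$-$\CA^e$-bimodule and as an $(\CA^\rev\boxtimes_\CB\CA)$-$\Mod_R$-bimodule respectively. Each of them is invertible if and only if the underlying bimodule is. In particular, if $\CA$ is invertible over $\CB$, then $\CB\simeq Z(\CA)$ and $\CA^\rev\boxtimes_\CB\CA\simeq\Fun(\CA,\CA)$.
\end{thm}

A finite semisimple $\C$-linear category $\CC$ has a base change $\CC_R$, a sum of copies of $\Mod_R$ indexed by the simple objects. Base change is symmetric monoidal. It commutes with relative tensor products over multi-fusion categories, because before and after base change such a product is the category of modules over the same separable algebra \cite{DSS}. It therefore induces a symmetric monoidal functor from the Morita 4-category of braided fusion categories \cite{BJS} to $\Alg_2(\PrR)$.

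We write $\bar\CC$ for $\CC$ with the opposite braiding. By \cite[Theorem 1.1 and Section 4]{BJSS}, $\CC_R$ is an invertible object whenever $\CC$ is a nondegenerate braided fusion category. Moreover, an indecomposable multi-fusion category with center $\CC'\boxtimes\bar\CC$ gives an invertible morphism $\CC'_R\to\CC_R$. Such a multi-fusion category exists exactly when $[\CC]=[\CC']$ in $\CW$ \cite{DMNO}.

\begin{lem}\label{lem:factor}
Let $\CC$ be a nondegenerate braided fusion category. A braided functor $\CC_R\to\CZ$ extends to a braided equivalence $\CC_R\boxtimes\CZ'\simeq\CZ$. Every other extension to a braided functor $\CC_R\boxtimes\CB\to\CZ$ comes from a braided functor $\CB\to\CZ'$.
\end{lem}

\begin{proof}
Let $\CZ'$ be the centralizer of the given functor \cite[Section 5.3.1]{Lu2}. The second claim is its universal property. The underlying dg category of $\CZ'$ is $\Fun_\CE(\CC_R,\CZ)$, where $\CE$ is the enveloping algebra of the $E_2$-algebra $\CC_R$, and the functor $\CC_R\boxtimes\CZ'\to\CZ$ is evaluation. Since $\CC_R$ is invertible, $\CE\simeq\Fun(\CC_R,\CC_R)$ by \cite[Theorem 1.4]{BJSS}. This is a matrix algebra over $\Mod_R$, so evaluation is an equivalence.
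\end{proof}

Let $\CC(G,Q)$ denote the pointed braided fusion category of a quadratic form $Q$ on a finite abelian group $G$ \cite{JS}.

\begin{lem}\label{lem:pointed}
Let $\CZ$ be a braided dg category generated by compact objects $L_\nu$, $\nu\in G$. Assume that $L_0=\one$, $L_\nu\otimes L_{\nu'}\simeq L_{\nu+\nu'}$ and $\Hom(L_\nu,L_{\nu'})=\delta_{\nu\nu'}R$. Let $Q(\nu)$ be the self-braiding of $L_\nu$. Then $\CZ\simeq\CC(G,Q)_R$ as braided dg categories.
\end{lem}

\begin{proof}
The objects $L_\nu$ and their equivalences form a grouplike $E_2$-space $X$ with $\pi_0X=G$ and $\pi_1X=\C^\times$. Its higher homotopy groups are complex vector spaces, and $\tau_{\le1}X$ is the braided categorical group classified by $Q$. Choose $N$ such that $Q$ takes values in $\mu_N$. Then $\tau_{\le1}X$ is induced from a braided categorical group $Y$ with $\pi_0Y=G$ and $\pi_1Y=\mu_N$.

The space $B^2Y$ is simply connected with finite homotopy groups, so its reduced cohomology with coefficients in a complex vector space vanishes. Hence there is no obstruction to lifting $B^2Y\to B^2\tau_{\le1}X$ to $B^2X$. A lift induces a braided functor from the $R$-linearization of $Y$ to $\CZ$. This linearization is a product of braided categories indexed by the characters of $\mu_N$, and the functor factors through the factor $\CC(G,Q)_R$ of the tautological character. The resulting functor sends the simple objects to the $L_\nu$, so it is an equivalence.
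\end{proof}

\section{Drinfeld centers and invertibility}

We prove two general criteria in this section. The first computes a Drinfeld center, and the second deduces invertibility from such a computation.

\begin{prop}\label{prop:center}
Let $\CA$ be rigid with $\End(\one)=R$. Let $\CZ_0\subset Z(\CA)$ be a direct summand containing $\one$, and let $\Sigma\ni\one$ be a finite set of dualizable objects of $Z(\CA)$. Suppose that the functors $b\otimes-$, $b\in\Sigma$, induce an equivalence $\bigoplus_{b\in\Sigma}\CZ_0\simeq Z(\CA)$. Let $I_0$ be the component of $I$ in $\CZ_0$, and assume the following.
\begin{enumerate}
\item The double braiding of $e=I_0(\one)$ with each $b\in\Sigma$ is the identity.
\item $\CA$ is generated by $\one$ and a set $\CK$ of compact objects killed by $I_0$.
\end{enumerate}
Then the right orthogonal $\CK^\perp$ consists of the objects $V\otimes\one$ with $V\in\Mod_R$. Moreover, $\CA$ is proper, and $V\mapsto V\otimes\one$ is an equivalence $\Mod_R\simeq\CZ_0$.
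\end{prop}

\begin{proof}
By (2) we have $U(\CZ_0)\subset\CK^\perp$, and in particular $\one\in\CK^\perp$. For $x\in\CK^\perp$, the cone of $\Hom(\one,x)\otimes\one\to x$ is right orthogonal to $\one$ and to $\CK$, so it vanishes. Thus $\CK^\perp\simeq\Mod_R$.

The inclusion of $\CK^\perp$ has a left adjoint $p:\CA\to\Mod_R$. It preserves compact objects because the inclusion preserves colimits. So $\Hom(c,\one)=p(c)^\vee$ is perfect for compact $c$, and $\CA$ is proper by rigidity.

Since $U(\CZ_0)\subset\CK^\perp$, we have $I_0=p(-)\otimes e$ and $Ue=H\otimes\one$ for some $R$-module $H$. For $z\in\CZ_0$ we have $\Hom(I(c),b\otimes z)=\Hom(Ub^*\otimes c,Uz)$. Therefore
\begin{equation}\label{eq:I}
 I(c)\simeq\bigoplus_{b\in\Sigma}b\otimes I_0(Ub^*\otimes c)\simeq\bigoplus_{b\in\Sigma}p_b(c)\otimes b\otimes e,
\end{equation}
where $p_b(c)=p(Ub^*\otimes c)$. For compact $c$ we have $p_b(c)=\Hom(c,Ub)^\vee$.

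Let $\eta:\one\to Ue$ be the unit of the adjunction, and let $\epsilon:Ue\to\one$ be the image of the counit $e\to\one$. Then $\epsilon\eta=1$. We claim that $H=R\eta$. If not, there are a homogeneous element $v$ of $H$ and a homogeneous linear form $\xi$ on $H$ with $\xi(\eta)=0$ and $\xi(v)=1$. We suppress the corresponding shifts. Define a natural endomorphism $\theta$ of $\Id_\CA$ by
$$\theta_c:\ c\xrightarrow{\eta\otimes1}Ue\otimes c\xrightarrow{\sigma_e(c)^{-1}}c\otimes Ue\xrightarrow{1\otimes\xi}c .$$
It induces two endomorphisms of the functor $UI$. One is $UI\theta$, in which $\theta$ acts on $x$ in \eqref{eq:monad}. The other, $\theta^\sharp$, is obtained by letting $\theta$ act on the last factor $c$.

\smallskip

\emph{The endomorphism $UI\theta$ is zero.} By (1), $\sigma_e(Ub)^{-1}=\sigma_b(Ue)^{}$ up to the order of the factors; precisely, $\sigma_e(Ub)^{-1}$ and $\sigma_b(Ue)$ are the same map $Ue\otimes Ub\to Ub\otimes Ue$. Naturality of $\sigma_b$ with respect to $\eta$ then gives $\theta_{Ub}=\xi(\eta)=0$. The Yoneda lemma identifies $\End(p_b)$ with $\End(Ub)$, and it takes $p_b\theta$ to $\theta_{Ub}$. So $p_b\theta=0$ for all $b$, and $UI\theta=0$ by \eqref{eq:I}.

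\smallskip

\emph{The identity of $\pi=p(-)\otimes\one$ factors through $\theta^\sharp$.} The functor $UI_0=p(-)\otimes Ue$ is a summand of $UI$. So $v$ defines a map $j:\pi\to UI$, and $\epsilon$ defines a map $r:UI\to\pi$. Apply \eqref{eq:adjoint} to $\Id_\one$ and to $\eta$. We find that $r\theta^\sharp$, evaluated at $\one$, is the projection $UI(\one)\to Ue$ followed by $\xi$. Hence $r\theta^\sharp j$ evaluates at $\one$ to $\xi(v)=1$. By the Yoneda lemma, evaluation at $\one$ is an isomorphism $\End(\pi)\simeq R$. So $r\theta^\sharp j=\Id_\pi$.

\smallskip

Now consider the two functors $\Fun(\CA,\CA)\to\CA$ given by
$$\Gamma(F)=\int^dF(d^*)\otimes d,\qquad \Gamma'(F)=\int^c c^*\otimes F(c).$$
By the Fubini theorem for coends,
$$\Gamma(UI)\simeq\int^{c,d}c^*\otimes d^*\otimes c\otimes d\simeq\Gamma'(UI).$$
Both $\Gamma(\theta^\sharp)$ and $\Gamma'(UI\theta)$ correspond to the action of $\theta$ on the third factor. So $\Gamma(\theta^\sharp)=0$, and hence $\omega=\Gamma(\pi)$ is zero. On the other hand, for compact $c$,
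\begin{equation}\label{eq:omega}
 \Hom(c,\omega)\simeq\int^d p(d^*)\otimes\Hom(c,d)\simeq p(c^*)\simeq\Hom(\one,c)^\vee .
\end{equation}
This is nonzero for $c=\one$, a contradiction.

Thus $\epsilon$ is invertible, and $e\simeq\one$ because $U$ is conservative. The category $\CZ_0$ is generated by the image of $I_0$, hence by the compact object $e$. Finally, $\End(e)=\Hom(\one,Ue)=R$.
\end{proof}

\begin{rem}\label{rem:serre}
The object $\omega$ of \eqref{eq:omega} satisfies
$$\Hom(x,y)^\vee\simeq\Hom(y\otimes x^*,\omega)\simeq\Hom(y,\omega\otimes x^{**})$$
for compact $x,y$. So $\CA$ has a Serre functor if $\omega$ is invertible.
\end{rem}

\begin{prop}\label{prop:invertible}
Let $\CA$ be a proper rigid category with $\End(\one)=R$ which has a Serre functor $S$. Let $\CC$ be a nondegenerate braided fusion category, and let $\CC_R\simeq Z(\CA)$ be a braided equivalence. Then $\CA$ is invertible over $\CC_R$.
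\end{prop}

\begin{proof}
Write $\CZ=Z(\CA)$. Let $\CM$ be $\CA$ regarded as a bimodule between $\CA^e$ and $\CZ$, and put $\CM^!=\Fun_{\CA^e}(\CM,\CA^e)$. By (R3), $\CM^!\boxtimes_{\CA^e}\CM\simeq\CZ$. We show that the evaluation $J:\CM\boxtimes_\CZ\CM^!\to\CA^e$ is an equivalence as well.

The action gives an $\CA^e$-bimodule functor
$$\Phi:\CA^e\to\Fun_\CZ(\CM,\CM)\simeq\CM\boxtimes_\CZ\Fun_\CZ(\CM,\CZ).$$
We have $\Phi J\simeq\Id_\CM\boxtimes_\CZ\kappa$, where $\kappa:\CM^!\to\Fun_\CZ(\CM,\CZ)$ sends $f$ to the functor $x\mapsto f(-)\odot x$. By (R3), both the source and the target of $\kappa$ are $\CA^\vee$.

Let $x,y\in\CA$ be compact and put $z=[y,-]\odot x\in\CZ$. By \eqref{eq:free}, $z$ is compact and $\Hom(z,\one)\simeq\Hom(x,y)$. Since $\CZ\simeq\CC_R$ is semisimple, we get
$$\Hom(\one,z)\simeq\Hom(z,\one)^\vee\simeq\Hom(S^{-1}y,x),$$
naturally in $x$ and $y$. Thus $\kappa$ sends $\Hom(y,-)$ to $\Hom(S^{-1}y,-)$, and it is an equivalence.

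It follows that $E=J(\Phi J)^{-1}\Phi$ is a bimodule endofunctor of $\CA^e$ with $E^2\simeq E$ and $\Phi E\simeq\Phi$. As an object of $Z(\CA^e)\simeq(\CC\boxtimes\bar\CC)_R$, it has the form $\bigoplus K_{b,b'}\otimes(b\boxtimes b')$, where $b,b'$ run over the simple objects and the $K_{b,b'}$ are $R$-modules. Evaluating $\Phi E(\one)\simeq\Id_\CM$ at $\one$ gives
$$\bigoplus K_{b,b'}\otimes Ub\otimes Ub'\simeq\one .$$
The objects $Ub\otimes Ub'$ are nonzero, and $\one$ is indecomposable. So $E$ is a shift of a simple object, and $E^2\simeq E$ forces $E\simeq\Id$. Hence $J$ is an equivalence, and $\CM$ is an invertible bimodule.

By Theorem \ref{thm:bjss}, the morphisms $a=\CA:\CC_R\to\Mod_R$ and $a'=\CA^\rev$ satisfy $a'a=\Id$ in the homotopy 1-category of $\Alg_2(\PrR)$. The endomorphism $\phi=aa'$ of the unit object acts on morphisms as a scalar, so $\phi\boxtimes\Id_{\CC_R}=a'\phi a=\Id$. Since $\CC_R$ is an invertible object, $\phi=\Id$.
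\end{proof}

\begin{lem}\label{lem:group}
Let $\CC$ be a nondegenerate braided fusion category. The existence of a rigid category invertible over $\CC_R$ depends only on the class $[\CC]\in\CW$. The classes for which one exists form a subgroup $\CW_0\subset\CW$, which is stable under Galois conjugation.
\end{lem}

\begin{proof}
If $[\CC']=[\CC]$, some multi-fusion category gives an invertible morphism $\CC'_R\to\CC_R$. Its composite with a rigid invertible morphism $\CC_R\to\Mod_R$ is rigid and invertible. If $\CA,\CA'$ are invertible over $\CC_R,\CC'_R$, then $\CA\boxtimes\CA'$ is invertible over $(\CC\boxtimes\CC')_R$, and $\CA^\rev$ is invertible over $\bar\CC_R$. Finally, the automorphisms of $\C$ act on $R$, hence on $\PrR$, compatibly with base change.
\end{proof}

\section{Quantum Borel categories}

Let $\g$ be a simple Lie algebra with weight lattice $P$, Weyl group $W$, Weyl vector $\rho$ and dual Coxeter number $h^\vee$. We normalize the invariant form so that long roots have square length 2. The coroot lattice $Q^\vee\subset P$ is then even and dual to $P$. Fix an integer $k\ge0$ with $(\g,k)\ne(E_8,0)$, and put
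$$\ell=k+h^\vee,\qquad q^a=\exp(\pi ia/\ell),\qquad M=\ell Q^\vee,\qquad W_\ell=W\ltimes M .$$
The group $W_\ell$ acts on $P\otimes\mathbb R$ as an affine reflection group, and its open fundamental alcove $\alc$ contains $\rho$. A weight is \emph{singular} if its stabilizer in $W_\ell$ is nontrivial. For $x\in P$, let $q^{2x}$ be the point $\mu\mapsto q^{2(\mu,x)}$ of the torus $\mathbb T=\operatorname{Spec}\C[P]$. Then $q^{2x}=q^{2x'}$ if and only if $x-x'\in M$.

Let $\Tilt$ be the ribbon category of tilting modules over Lusztig's quantum group at $q$, with the conventions of \cite{BK}. We use the following facts \cite{AP,BK,Sa}. Tilting modules have no higher extensions between them, and their characters span $\C[P]^W$. The quotient of $\Tilt$ by negligible morphisms is a modular category $\CC(\g,k)$, with simple objects $V_y$ indexed by the weights $y$ such that $y+\rho\in\alc$. For $V\in\Tilt$, the partial trace over $V$ of the double braiding on $V_y\otimes V$ is the scalar $\ch V(q^{2(y+\rho)})$.

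\smallskip

Let $\CR$ be the category of finite-dimensional $P$-graded modules over the positive Borel part of the quantum group. Each object is filtered by the one-dimensional modules $L_\lambda$, $\lambda\in P$. The element $K_{2\rho}$ gives a pivotal structure on $\CR$, compatible with that of $\Tilt$, for which the right dimension of $L_\mu$ is $q^{2(\rho,\mu)}$.

In the braiding $c_{N,V}:N\otimes V\to V\otimes N$, only the positive Borel part acts on the first factor. So $c_{N,V}$ is defined for $N\in\CR$ and $V\in\Tilt$ (see \cite[Section 7]{NP}). When the first factor is $L_\lambda$, the formula reduces to the flip multiplied by $q^{(\lambda,\mu)}$ on the weight space $\mu$. It then defines an isomorphism $c_{L_\lambda,N}$ in $\CR$ for every $N\in\CR$. We obtain half-braidings
$$\sigma_V(N)=c_{N,V},\qquad\sigma_{L_\mu}(N)=c_{L_\mu,N}^{-1},$$
for which $V$ and $L_\mu$ centralize each other. They give a braided functor $\Tilt\boxtimes\CP\to Z(\CR)$, where $\CP$ is the category of $P$-graded vector spaces with braiding $q^{-(\lambda,\mu)}$.

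Let $\CG$, $\CP_R$ and $\CB$ be obtained from $K^b(\Tilt)$, $D^b(\CP)$ and $D^b(\CR)$ by ind-completion and extension of scalars to $R$. They are rigid. All tensor products above are exact, so we get a braided functor $\CG\boxtimes\CP_R\to Z(\CB)$. Semisimplification gives a braided functor $\CG\to\CT$, where $\CT=\CC(\g,k)_R$.

\begin{defn}
The \emph{quantum Borel category} of $(\g,k)$ is $\CA=\CT\boxtimes_\CG\CB$.
\end{defn}

This is a rigid category with a monoidal functor $\CB\to\CA$ and a braided functor $\CT\boxtimes\CP_R\to Z(\CA)$, and these functors are compatible with the half-braidings above. We keep the names of objects when passing to $\CA$ or $Z(\CA)$. Every object of $\CC(\g,k)$ comes from $\Tilt$, so $\CA$ is generated by the $L_\lambda$.

\begin{lem}\label{lem:kempf}
The functor $\CT\to\CA$ is fully faithful. In particular, $\End_\CA(\one)=R$.
\end{lem}

\begin{proof}
Kempf's vanishing theorem holds at every root of unity \cite{APW,RH,Wo}. Together with the tensor identity, it implies that restriction to the Borel part preserves all Ext groups. Hence $\CG\to\CB$ is fully faithful. Its right adjoint preserves colimits, and it is $\CG$-linear by (R1). So the adjunction and its invertible unit are preserved by $\CT\boxtimes_\CG-$.
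\end{proof}

By Lemma \ref{lem:factor},
$$Z(\CA)\simeq\CT\boxtimes\CZ'=\bigoplus_yV_y\otimes\CZ',$$
and the objects $L_\mu$ lie in $\CZ'$. For $z\in Z(\CA)$, write the double braiding on $z\otimes L_\mu$ as $t_z^\mu\otimes1$. The automorphism $t^\mu_z$ is natural in $z$, and it is multiplicative in both $\mu$ and $z$. It equals $1$ on $V_y$ and $q^{-2(\mu,\nu)}$ on $L_\nu$. For $V\in\Tilt$, let $\chi^V_z$ be the partial trace over $V$ of the double braiding on $z\otimes V$. If $z\in V_y\otimes\CZ'$, then $\chi^V_z=\ch V(q^{2(y+\rho)})$.

\begin{lem}\label{lem:hc}
Let $z\in Z(\CA)$ and $V\in\Tilt$, and let $m_V(\mu)$ be the multiplicity of the weight $\mu$ in $V$. For every morphism $f:L_\lambda\to Uz$ in $\CA$,
$$U(\chi_z^V)\circ f=\sum_\mu m_V(\mu)\,q^{2(\mu,\lambda+\rho)}\,U(t_z^\mu)\circ f .$$
\end{lem}

\begin{proof}
For $N\in\CR$ consider the composite
$$g_N:\ L_\lambda\otimes N\xrightarrow{c_{L_\lambda,N}}N\otimes L_\lambda\xrightarrow{1\otimes f}N\otimes Uz\xrightarrow{\sigma_z(N)}Uz\otimes N,$$
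and let $\tau(N):L_\lambda\to Uz$ be its right partial trace over $N$. Both $g$ and the pivotal structure extend to natural transformations of exact functors on $D^b(\CR)$. They therefore define a map $L_\lambda\otimes\int^NN\otimes N^*\to Uz$, and hence a map
$$HH_*(D^b(\CR))=\int^N\Hom(\one,N\otimes N^*)\longrightarrow\Hom(L_\lambda,Uz).$$
This map sends the class of $\Id_N$ to $\tau(N)$. The class of $\Id_N$ in Hochschild homology is additive on exact sequences \cite{Ke}. So $\tau(V)=\sum_\mu m_V(\mu)\tau(L_\mu)$.

For $N=V$ we have $c_{L_\lambda,V}=\sigma_V(L_\lambda)$. By naturality of $\sigma_V$, the map $g_V$ is $f\otimes1$ followed by the double braiding. Thus $\tau(V)=U(\chi^V_z)\circ f$.

For $N=L_\mu$ we have $c_{L_\lambda,L_\mu}=q^{2(\lambda,\mu)}\sigma_{L_\mu}(L_\lambda)$. The same argument gives $\tau(L_\mu)=q^{2(\lambda,\mu)}q^{2(\rho,\mu)}U(t^\mu_z)\circ f$.
\end{proof}

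We say that $z$ has \emph{type} $(y,\nu)$, where $\nu\in P/M$, if $z\in V_y\otimes\CZ'$ and $t^\mu_z=q^{-2(\mu,\nu)}$ for all $\mu\in P$.

\begin{lem}\label{lem:blocks}
There is a decomposition $Z(\CA)=\bigoplus_{y,\nu}\CZ_{y,\nu}$ with the following properties.
\begin{enumerate}
\item Every object of type $(y,\nu)$ lies in $\CZ_{y,\nu}$.
\item The component of $I(L_\lambda)$ in $\CZ_{y,\nu}$ has type $(y,\nu)$. It vanishes unless $\lambda+\rho-\nu\in W_\ell(y+\rho)$.
\item Tensoring with $V_y\otimes L_\nu$ is an equivalence $\CZ_{0,0}\to\CZ_{y,\nu}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z$ be the component of $I(L_\lambda)$ in $V_y\otimes\CZ'$. Apply Lemma \ref{lem:hc} to the morphism $f$ adjoint to the projection $I(L_\lambda)\to z$. The projection is a split epimorphism, so in $\pi_0\End(z)$ we obtain
$$\sum_\mu m_V(\mu)\,q^{2(\mu,\lambda+\rho)}\,t^\mu_z=\ch V(q^{2(y+\rho)})\qquad\text{for all }V\in\Tilt .$$
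Consider the algebra homomorphism $\C[P]\to\pi_0\End(z)$ which sends the basis element $\mu$ to $q^{2(\mu,\lambda+\rho)}t^\mu_z$. The characters $\ch V$ span $\C[P]^W$, so it factors through the coordinate ring of the fiber of $\mathbb T\to\mathbb T/W$ containing $q^{2(y+\rho)}$. Since $y+\rho\in\alc$, this point has trivial stabilizer in $W$. Hence the fiber is reduced and consists of the points $q^{2w(y+\rho)}$, $w\in W$. Splitting the corresponding idempotents, we write $z$ as a finite sum of compact objects of types $(y,\lambda+\rho-w(y+\rho))$.

Let $\CZ_{y,\nu}$ be generated by the summands of type $(y,\nu)$ so obtained, for all $\lambda$. Objects of different types are orthogonal by naturality of $t^\mu$, and the $I(L_\lambda)$ generate $Z(\CA)$. This gives the decomposition, together with (1) and (2).

Tensoring with $V_y\otimes L_\nu$ is an equivalence $\CZ'\to V_y\otimes\CZ'$ which takes type $(0,\nu')$ to type $(y,\nu+\nu')$. This proves (3).
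\end{proof}

Put $\CZ_0=\CZ_{0,0}$, and let $I_0$ be the component of $I$ in $\CZ_0$. Let $\CK$ consist of the following compact objects of $\CA$:
\begin{itemize}
\item $L_\lambda$, where $\lambda+\rho\notin W_\ell\rho$;
\item $V\otimes L_\lambda$, where $V\in\Tilt$ and $\lambda+\rho$ is singular.
\end{itemize}

\begin{lem}\label{lem:wall}
The functor $I_0$ kills $\CK$. In the quotient of $\CA$ by the subcategory generated by $\CK$, each $L_{w\rho-\rho}$ with $w\in W_\ell$ is a shift of $\one$. In particular, $\one$ and $\CK$ generate $\CA$.
\end{lem}

\begin{proof}
By adjunction, the component of $I(L_\lambda)$ in $\CZ_{y,0}$ is $V_y\otimes I_0(V_y^*\otimes L_\lambda)$. By Lemma \ref{lem:blocks}(2), it vanishes for $y=0$ if $\lambda+\rho\notin W_\ell\rho$, and for all $y$ if $\lambda+\rho$ is singular. In $\CA$, every tilting module is a sum of objects $V_y^*$. So $I_0$ kills $\CK$.

Let $s_0,\dots,s_r$ be the reflections in the walls of $\alc$, and fix $s=s_i$. We claim that there is a weight $x$ in the closure of $\alc$ with stabilizer $\{1,s\}$. Let $a_0=1,a_1,\dots,a_r$ be the comarks, whose sum is $h^\vee$. Such an $x$ is a solution of $\sum_{j\ne i}a_jn_j=\ell$ in positive integers. So we need $k+a_i$ to be a nonnegative integer combination of the $a_j$ with $j\ne i$. One of these $a_j$ equals 1 unless $\g=E_8$ and $i=0$. In that case 2 and 3 occur among them, and $k+a_0\ge2$. This proves the claim.

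For $w'\in W_\ell$ we have $|w'\rho-x|\ge|\rho-x|$, with equality exactly when $w'\in\{1,s\}$. Indeed, if $w'\ne1$, some wall of $\alc$ separates $w'\rho$ from $\alc$. Reflection in this wall shortens $w'$, and it decreases the distance to $x$ unless the wall contains $x$.

Let $V$ be the indecomposable tilting module whose highest weight is $W$-conjugate to $\rho-x$. Its weights $\mu$ satisfy $|\mu|\le|\rho-x|$, and the conjugates of $\rho-x$ have multiplicity one. For $w\in W_\ell$, the object $V\otimes L_{wx-\rho}\in\CK$ is filtered by the lines $L_{wx+\mu-\rho}$. Such a line belongs to $\CK$ unless $wx+\mu\in W_\ell\rho$, and by the distance estimate this forces $wx+\mu\in\{w\rho,ws\rho\}$. Both cases occur exactly once, because $w\rho-wx$ and $ws\rho-wsx$ are $W$-conjugate to $\rho-x$.

Therefore $L_{w\rho-\rho}$ and $L_{ws\rho-\rho}$ are shifts of each other in the quotient. The reflections $s_i$ generate $W_\ell$, and the lemma follows.
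\end{proof}

The formula $\nu\mapsto q^{-(\nu,\nu)}$ defines a nondegenerate quadratic form on $P/M$. Let $\CD(\g,k)$ be the corresponding pointed category.

\begin{thm}\label{thm:borel}
The quantum Borel category $\CA$ has Drinfeld center $(\CC(\g,k)\boxtimes\CD(\g,k))_R$, and it is invertible over this center.
\end{thm}

\begin{proof}
Let $\Sigma$ consist of the objects $V_y\otimes L_\nu$, where $\nu$ runs over a set of representatives of $P/M$ containing $0$. The object $e=I_0(\one)$ has type $(0,0)$, so it centralizes $\Sigma$. By Lemmas \ref{lem:kempf}, \ref{lem:blocks} and \ref{lem:wall}, Proposition \ref{prop:center} applies. Hence $\CA$ is proper and $\CZ_0\simeq\Mod_R$. It follows that $\CZ'$ is the direct sum of the copies of $\Mod_R$ generated by the $L_\nu$.

For $m\in M$, the invertible object $L_m$ lies in $\CZ_0$, so it is $\one$ or $\one[1]$. Its self-braiding $q^{-(m,m)}$ is $1$ because $Q^\vee$ is even, whereas that of $\one[1]$ is $-1$. So $L_m\simeq\one$. Lemma \ref{lem:pointed} now gives $\CZ'\simeq\CD(\g,k)_R$, which proves the first claim.

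By Proposition \ref{prop:invertible} and Remark \ref{rem:serre}, it remains to show that the object $\omega$ of \eqref{eq:omega} is invertible. For compact $c$ we have
$$\Hom(c,\omega\otimes L_{-2\rho})\simeq p(L_{-2\rho}\otimes c^*).$$
The operation $c\mapsto L_{-2\rho}\otimes c^*$ preserves $\CK$ up to isomorphism. Indeed, it replaces $\lambda+\rho$ by its negative, and both $W_\ell\rho$ and the set of singular weights are stable under negation. Hence $\omega\otimes L_{-2\rho}$ lies in $\CK^\perp$, and it equals $p(L_{-2\rho})\otimes\one$. Since $-\rho\in W\rho$, the module $p(L_{-2\rho})$ has rank one by Lemma \ref{lem:wall}. So $\omega$ is a shift of $L_{2\rho}$.
\end{proof}

\begin{exam}
Let $\g=\mathfrak{sl}_2$ and $k=0$, and identify $P$ with $\mathbb Z$. The two-dimensional module is negligible, so $L_2\simeq\one[1]$ in $\CA$. The center is the pointed category on $\mathbb Z/4$ with the form $\exp(-\pi i\nu^2/4)$, whose Witt class is nontrivial. The object $L_2$ is a fermion, and it is its shift $L_2[1]$ that maps to the unit of $\CA$.
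\end{exam}

\section{A symmetric monoidal $(\infty,3)$-category}

\begin{defn}
A \emph{derived multi-fusion category} (DMFC) is a saturated rigid category $\CA$ such that the unit of $Z(\CA)$ is compact.
\end{defn}

The base change of a multi-fusion category is a DMFC. The class of DMFC's is closed under $\boxtimes$ and reversal.

\begin{lem}\label{lem:saturated}
Let $\CA$ be a DMFC.
\begin{enumerate}
\item If $\CM$ and $\CN$ are saturated right and left $\CA$-modules, then $\CM\boxtimes_\CA\CN$ is saturated.
\item If $\CM$ and $\CN$ are saturated left $\CA$-modules, then an object of $\Fun_\CA(\CM,\CN)$ is compact if and only if it preserves compact objects.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $\mathcal X=\CM\boxtimes\CN$, so that $\CM\boxtimes_\CA\CN=\mathcal X\boxtimes_{\CA^e}\CA$. The functor $s$ of (R2) is induced by the multiplication $m:\CA^e\to\CA$, and its right adjoint $s^R$ is induced by $m^R=[\one,-]$. The object $m^R(\one)$ is compact because $\CA$ is saturated, and $s^Rs$ is the action of this object. So $s^R$ preserves compact objects, and $\CM\boxtimes_\CA\CN$ is proper.

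The unit of $Z(\CA)$ is compact, so it lies in the thick subcategory generated by the $I(c)$ with $c$ compact. Apply $\mathcal X\boxtimes_{\CA^e}-$. We find that the identity of $\CM\boxtimes_\CA\CN$ lies in the thick subcategory generated by the functors $sgs^R$, where $g$ is the action of a compact object on $\mathcal X$. Since $\mathcal X$ is saturated, $g$ lies in the thick subcategory generated by the functors $\Hom(x,-)\otimes x'$ with $x,x'$ compact. Hence the identity lies in the thick subcategory generated by the compact functors $\Hom(sx,-)\otimes sx'$. This proves smoothness.

(2) By (R2), (R3) and (1), $\Fun_\CA(\CM,\CN)$ is saturated, and it is generated by the compact objects $[x,-]\odot y$ with $x,y$ compact. By \eqref{eq:free}, a functor $G$ is therefore compact if and only if all the modules $\Hom(y,G(x))$ are perfect. This means that $G(x)$ is compact for all compact $x$.
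\end{proof}

Let $\DMFC$ be the following subcategory of $\Alg_1(\PrR)$. Its objects are the DMFC's, its morphisms are the saturated bimodules, and its 2-morphisms are the bimodule functors preserving compact objects. All higher morphisms between these are included. By Lemma \ref{lem:saturated}(1) and (R2), this is a symmetric monoidal $(\infty,3)$-category.

\begin{thm}\label{thm:dual}
The symmetric monoidal $(\infty,3)$-category $\DMFC$ has duals.
\end{thm}

\begin{proof}
We treat objects, morphisms and 2-morphisms in turn.

$(1)$ An object $\CA$ has the dual $\CA^\rev$. Evaluation and coevaluation are given by the regular bimodule, which is saturated.

$(2)$ Let $\CM$ be a saturated $\CA$-$\CA'$-bimodule. By (R3), it has the adjoint $\Fun_\CA(\CM,\CA)$ in $\Alg_1(\PrR)$, whose underlying category $\CM^\vee$ is saturated. The unit and counit are
$$\CA'\to\Fun_\CA(\CM,\CM),\quad a\mapsto-\odot a,$$
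$$\CM\boxtimes_{\CA'}\Fun_\CA(\CM,\CA)\to\CA,\quad x\boxtimes f\mapsto f(x).$$
Both preserve compact objects, by Lemma \ref{lem:saturated}(2) and (R2). The other adjoint is obtained by exchanging the roles of $\CA$ and $\CA'$.

$(3)$ A 2-morphism is a functor between saturated categories which preserves compact objects. It has left and right adjoints preserving compact objects, and these are bimodule functors by (R1).
\end{proof}

\begin{thm}\label{thm:main}
Let $\CC$ be a nondegenerate braided fusion category with $[\CC]\in\CW_{CS}$. Then there is a DMFC $\CA$ with a braided equivalence $\CC_R\simeq Z(\CA)$, such that $\CA$ is invertible over $\CC_R$. In particular, $\CA$ is a fully dualizable object of $\Alg_1(\PrR)$.
\end{thm}

\begin{proof}
We first show that $\CW_{CS}$ is contained in the subgroup $\CW_0$ of Lemma \ref{lem:group}. For a nondegenerate even lattice $\Lambda$, let $[\Lambda]$ be the Witt class of the pointed category of $\Lambda^*/\Lambda$ with the form $\exp(\pi i(x,x))$. Let $\langle n\rangle$ be the rank one lattice with a generator of square $n$. By \cite{Wa}, every pointed class has the form $[\Lambda]$. Passing to a sublattice of finite index does not change $[\Lambda]$, and pointed classes have order dividing 8 \cite[Section 5.3]{DMNO}. Diagonalizing $\Lambda$ over $\mathbb Q$, we see that the pointed classes are generated by the classes $[\langle2a\rangle]=[\langle8a\rangle]$, $a\ge1$.

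Take $\g=\mathfrak{sp}_{2n}$ and $k=0$. Then $\CC(\g,0)$ is trivial, $\ell=n+1$ and $Q^\vee=\langle2\rangle^{\oplus n}$. So $[\CD(\g,0)]=-n[\langle2n+2\rangle]$, and this class lies in $\CW_0$ by Theorem \ref{thm:borel}. For $n=4a-1$ the coefficient $n$ is odd, whence $[\langle8a\rangle]\in\CW_0$. Thus all pointed classes lie in $\CW_0$.

Theorem \ref{thm:borel} now gives $[\CC(\g,k)]\in\CW_0$ for all $\g$ and $k$, the excluded category $\CC(E_8,0)$ being trivial. Since $\CW_0$ is a Galois stable subgroup, it contains $\CW_{CS}$.

So there is a rigid $\CA$ which is invertible over $\CC_R$. We check that any such $\CA$ is a DMFC. By Theorem \ref{thm:bjss}, $Z(\CA)\simeq\CC_R$, which has a compact unit. The category $\CE=\CA^\rev\boxtimes_{\CC_R}\CA$ is rigid and is monoidally equivalent to $\Fun(\CA,\CA)$. Hence $\Id_\CA$ is compact, and $\CA$ is smooth. As $\CA$ is an invertible $\CE$-$\Mod_R$-bimodule, evaluation factors as
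$$\CA^\vee\boxtimes\CA\to\CA^\vee\boxtimes_\CE\CA\simeq\Mod_R .$$
It preserves compact objects by (R2), so $\CA$ is proper. The last assertion follows from Theorem \ref{thm:dual}.
\end{proof}

\begin{cor}\label{cor:kernel}
The homomorphism from $\CW$ to the Picard group of $\Alg_2(\PrR)$ vanishes on $\CW_{CS}$. In particular, its kernel has infinite rank.
\end{cor}

\begin{proof}
This follows from Theorem \ref{thm:main} and from the result of \cite{DNO} on the classes $[\CC(\mathfrak{sl}_2,k)]$.
\end{proof}

An object of the $(4,3)$-category of \cite{Zh} is a pair $\FC=(\CC_1,\CC_2)$, where $\CC_1$ is an indecomposable unitary multi-fusion category and $\CC_2$ is a modular subcategory of $Z(\CC_1)$. Its center $Z(\FC^\sharp)$ is the centralizer of $\CC_2$, so that $Z(\CC_1)\simeq Z(\FC^\sharp)\boxtimes\CC_2$. Tensoring $\CC_1$ over $\CC_2$ with an invertible morphism changes the enrichment, and in \cite{Zh} it yields an equivalent object. Over $R$, the same operation can remove the enrichment altogether.

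\begin{cor}\label{cor:enriched}
Let $\FC=(\CC_1,\CC_2)$ be as above, with $[Z(\FC^\sharp)]\in\CW_{CS}$. Then there is a DMFC $\CA$ invertible over $(\bar\CC_2)_R$, and $(\CC_1)_R\boxtimes_{(\CC_2)_R}\CA$ is a DMFC with Drinfeld center $Z(\FC^\sharp)_R$.
\end{cor}

\begin{proof}
The category $\CC_1$ gives an invertible morphism $Z(\FC^\sharp)_R\to(\bar\CC_2)_R$, and $[\bar\CC_2]=[Z(\FC^\sharp)]$. So $\CA$ exists by Theorem \ref{thm:main}. The composite of the two morphisms is rigid and invertible over $Z(\FC^\sharp)_R$. It is therefore a DMFC, by the last paragraph of the proof of Theorem \ref{thm:main}.
\end{proof}

We close by describing the associated field theory. This is the only place where the cobordism hypothesis is used. Let $\CC$ and $\CA$ be as in Theorem \ref{thm:main}. Then $\CA$ defines a fully extended framed 3D TQFT $\CZ_\CA$ with values in $\DMFC$. Its value on the circle bounding a disk is $Z(\CA)\simeq\CC_R$. A closed surface receives a perfect $R$-module, and a closed 3-manifold receives an element of $\pi_0R=\C$.

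As a monoidal category, $\CA$ is the composite
$$\Mod_R\xrightarrow{\ \CC_R\ }\CC_R\xrightarrow[\simeq]{\ \CA\ }\Mod_R$$
in $\Alg_2(\PrR)$. The first arrow is the base change of Zheng's object $(\CC,\bar\CC)$, and the second is a fully local trivialization of the framed Crane-Yetter theory of $\CC$. So $\CZ_\CA$ is the theory of \cite{Zh} with its anomaly trivialized. Two trivializations differ by an invertible object of $\Alg_1(\PrR)$, so $\CC$ determines $\CZ_\CA$ up to an invertible theory. We have not computed this invertible factor for the categories constructed above. By Theorem \ref{thm:bjss}, $\CA\boxtimes\CA^\rev$ is Morita equivalent to $\CC_R$. Hence the double of $\CZ_\CA$ is the base change of the extended Turaev-Viro theory of $\CC$.

\begin{rem}
The regular module of $\CA$ is a nonzero morphism $\Mod_R\to\CA$ in $\DMFC$, so by Theorem \ref{thm:dual} it defines a topological boundary theory for $\CZ_\CA$. Freed and Teleman \cite{FT} showed that a nonzero boundary theory forces $[\CC]=0$, provided that fusion categories form a full subcategory of the target. They do not form a full subcategory of $\DMFC$, and Theorem \ref{thm:main} shows that the conclusion then fails.
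\end{rem}

\begin{rem}
We do not know whether $\CW_0=\CW$. Propositions \ref{prop:center} and \ref{prop:invertible} apply to any Witt class, but our verification of their hypotheses uses the filtration of tilting modules by lines. We have no substitute for this filtration in a general braided fusion category. The question of \cite[Section 4]{BJSS} in its original, non-derived form is also not settled here.
\end{rem}

\end{document}
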